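\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\ep}{\epsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}

\title{Sharp modeling error and optimal mobility for the\\ Flory-Huggins-Cahn-Hilliard-Navier-Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the exact order of the error that is made when a two-phase flow with surface tension is replaced by the Cahn-Hilliard-Navier-Stokes (CHNS) system, with Flory-Huggins potential, interface width $\ep$ and mobility $m$. The result holds in two and three dimensions, as long as the two-phase flow is smooth, for every weak solution that starts from the standard transition profile. The error in each smooth space-time observable of the velocity and the interface is at most a constant multiple of
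\[
m+\sqrt{\ep m}+\ep^3/m .
\]
Unless the interfacial area is constant in time, one explicit observable obeys the matching lower bound whenever this quantity is at most one. Therefore the optimal mobility is $m\sim\ep^{5/3}$ and the best possible order is $4/3$, while the customary choices $m\sim\ep$ and $m\sim\ep^2$ are exactly first order accurate. A rough error estimate is obtained from a relative energy that is adapted to a diffusive layer around the interface. A duality argument then doubles the rate. No separation property or extra regularity of the CHNS solution is assumed.

\bigskip
\noindent{\bf Key words and phrases}: Cahn-Hilliard-Navier-Stokes system, Flory-Huggins energy potential, optimal mobility, sharp interface limit, rough and refined error estimates, duality

\noindent{\bf AMS subject classification}: 35B25, 35Q35, 35R35, 65M15, 76D45
\end{abstract}

\section{Introduction}

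Let $\Omega$ be a bounded smooth domain or a flat torus, of dimension $d=2$ or $d=3$. For a phase variable $-1<\phi<1$, the Flory-Huggins free energy is $E_\ep(\phi)=\int_\Omega e_\ep\,dx$, where
\begin{equation}\label{energy}
e_\ep=\frac\ep2|\nabla\phi|^2+\frac1\ep W(\phi),\qquad
W(\phi)=(1+\phi)\ln(1+\phi)+(1-\phi)\ln(1-\phi)-\frac{\theta_0}2\phi^2+W_0 .
\end{equation}
Here $\theta_0>2$, so that $W$ has two wells $\pm a$, and $W_0$ is chosen so that $W(\pm a)=0$. The CHNS system \cite{LiuShen} reads
\begin{align}
&\partial_tu+u\cdot\nabla u+\nabla p-\nu\Delta u=\mu\nabla\phi,\qquad\nabla\cdot u=0,\label{NS}\\
&\partial_t\phi+u\cdot\nabla\phi=m\Delta\mu,\label{CH}\\
&\mu=\ep^{-1}W'(\phi)-\ep\Delta\phi,\label{mu}
\end{align}
with $u=0$ and $\partial_n\phi=\partial_n\mu=0$ on $\partial\Omega$. The viscosity $\nu>0$ is fixed, and $m>0$ is the mobility. The energy law takes the form
\begin{equation}\label{law}
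\Big[E_\ep(\phi)+\frac12\|u\|^2\Big]_0^t+\int_0^t\big(\nu\|\nabla u\|^2+m\|\nabla\mu\|^2\big)\,dt'\le0 .
\end{equation}

For fixed $\ep$ and $m$, the discretization of this system is well developed. Chen, Jing, Liu, Wang and Wang \cite{CJLWW} proved second order convergence of a positivity-preserving scheme, for smooth solutions that stay away from $\pm1$. Their equations are \eqref{NS}--\eqref{mu} with $m=\ep$, when their surface tension parameter is $1/\ep$. For error bounds that are polynomial in $1/\ep$, see \cite{GLL}. In most computations, however, the object of interest is a flow of two immiscible fluids with a sharp interface. Then $\ep$ and $m$ are numerical parameters, and they cause a modeling error that no mesh refinement removes. One needs to know how large this error is and which mobility makes it smallest.

Several answers have been proposed, in the form $m\sim\ep^\alpha$. Jacqmin \cite{Jacqmin} suggested $1\le\alpha<2$. The formal expansion of Abels, Garcke and Gr\"un \cite{AGG} recovers the classical two-phase flow for $\alpha=1$. Magaletti et al.\ \cite{Magaletti} argued for $\alpha=2$. In adaptive computations of oscillating droplets, Demont, Stoter and van Brummelen \cite{DSB} observed that neither integer is optimal, and found an exponent of about $1.7$.

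The rigorous theory is much less complete. Abels and Lengeler \cite{AL} obtained varifold limits, without a rate, for $0\le\alpha<1$. They also gave radial examples of non-convergence for $\alpha>3$. Abels and Marquardt \cite{AM} obtained rates for a planar Stokes/Cahn-Hilliard system with fixed mobility, which has a different limit. The closest work is that of Abels, Fischer and Moser \cite{AFM}, in which \eqref{CH} is replaced by an Allen-Cahn equation. They proved an upper bound $C(m+\ep/\sqrt m)$ for $0<\alpha<2$; see \cite{AFLM} for later developments on that model. We know of no published convergence rate for the CHNS system with vanishing mobility.

In this article we prove that the modeling error is of the exact order
\begin{equation}\label{delta}
\delta:=\min\Big\{1,\ m+\sqrt{\ep m}+\frac{\ep^3}m\Big\} .
\end{equation}
Each term has a simple origin. The first is the diffusive flux through the bulk. The last is the energy spent in restoring a transition profile that the flow keeps stretching. These two alone would suggest $\alpha=3/2$. The middle term arises because curvature shifts the bulk value of $\phi$ by $O(\ep)$, an effect known from the shrinkage of drops \cite{YZF}. Near the wells, \eqref{CH} is a heat equation with diffusivity of order $m/\ep$. For $m<\ep$ the shift thus fills a layer of width $\sqrt{m/\ep}$, and the mass $\ep\sqrt{m/\ep}$ of this layer is taken from the interface. Balancing the last two terms gives $m=\ep^{5/3}$ and $\delta\sim\ep^{4/3}$.

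The analysis uses the relative energy of Fischer and Hensel \cite{FH}, in the diffuse form of \cite{FLS,HL}. The idea of controlling the failure of equipartition by the dissipation is due to \cite{AFM} in the Allen-Cahn case. Three further ingredients are needed here. First, the equipartition defect is bounded through $\ep^{3/2}\|\nabla\mu\|$, by a test function with zero mean on every normal line. Second, all errors of size $\ep$ have to be avoided, since $\delta$ may be smaller than $\ep$. For this purpose the phase error is measured linearly in $\phi$ inside the diffusive layer and nonlinearly outside it. This leads to a rough estimate of order $\sqrt\delta$. Third, we test with a solution of the adjoint linearized free boundary problem, in the manner of the Aubin-Nitsche argument, and obtain a refined estimate of order $\delta$. The lower bound comes from the energy law.

Section~\ref{sec:main} introduces the two-phase flow and states the main result. The proof occupies Section~\ref{sec:proof}, and Section~\ref{sec:end} contains concluding remarks. Two technical propositions are proved in the appendices.

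\section{The two-phase flow and the main result}\label{sec:main}

\subsection{Weak solutions and the limit problem}

The potential is even and smooth, vanishes at $\pm a$, and satisfies $W\ge c(|\phi|-a)^2$. We set
\[
s=\sqrt{2W}\,\mathbf 1_{[-a,a]},\qquad\psi(\phi)=\int_0^\phi s,\qquad\sigma=2\psi(a).
\]
The function $s$ is Lipschitz, and comparable to $a-|\phi|$ on $[-a,a]$. The transition profile $q$ solves $q'=s(q)$, $q(0)=0$. It is odd, $q''=W'(q)$, and its derivatives decay exponentially. We write $\|\cdot\|$ for the $L^2(\Omega)$ norm, and $(\nabla u)_{ij}=\partial_ju_i$. Integrals without a domain are taken over $\Omega$.

A \emph{weak solution} has
\[
u\in C_w([0,T];L^2)\cap L^2(0,T;H_0^1),\quad
\phi\in C_w([0,T];H^1)\cap L^2(0,T;H^2),\quad\mu\in L^2(0,T;H^1).
\]
It satisfies \eqref{NS} and \eqref{CH} weakly, \eqref{mu} almost everywhere together with $\partial_n\phi=0$, and \eqref{law} for every $t$. Such solutions exist globally \cite{Abels}. Two standard identities will be used. If $Y\in C^1(\overline\Omega)$ vanishes on $\partial\Omega$, then for almost every $t$
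\begin{equation}\label{stress}
\int\mu\,Y\cdot\nabla\phi=\int\big(\ep\nabla\phi\otimes\nabla\phi:\nabla Y-e_\ep\nabla\cdot Y\big).
\end{equation}
If $b'$ is bounded and Lipschitz and $\zeta$ is smooth, then
\begin{equation}\label{chain}
\frac d{dt}\int b(\phi)\zeta=\int b(\phi)(\partial_t+u\cdot\nabla)\zeta-m\int\nabla\mu\cdot\nabla(b'(\phi)\zeta).
\end{equation}

Let $\Gamma_t\subset\Omega$, $0\le t\le T$, be a smooth family of closed hypersurfaces that separate two phases $\Omega_t^\pm$. Let $r$ be the signed distance to $\Gamma_t$, positive in $\Omega_t^+$, and put $n=\nabla r$ and $H=-\Delta r|_{\Gamma_t}$. With $D_t=\partial_t+v\cdot\nabla$, the classical two-phase flow is
\begin{equation}\label{sharp}
\begin{aligned}
&D_tv+\nabla\bar p-\nu\Delta v=0,\quad\nabla\cdot v=0&&\text{in }\Omega_t^\pm,\\
&[v]=0,\quad[\bar p]n-\nu[\nabla v+\nabla v^T]n=\sigma Hn,\quad D_tr=0&&\text{on }\Gamma_t,
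\end{aligned}
\end{equation}
with $v=0$ on $\partial\Omega$. A function is called \emph{piecewise smooth} if it is smooth up to the boundary in each of the two space-time phases. Throughout, we fix a piecewise smooth solution of \eqref{sharp} on $[0,T]$; see \cite{KPW} for local existence and smoothing. It satisfies
\begin{equation}\label{law0}
\frac d{dt}\Big(\sigma|\Gamma_t|+\frac12\|v\|^2\Big)=-\nu\|\nabla v\|^2,\qquad
\frac d{dt}|\Gamma_t|=-\int_{\Gamma_t}H\,v\cdot n .
\end{equation}
Let $\cX$ be the class of piecewise smooth, divergence-free fields $\eta$ such that $\eta$ and $\nabla\eta$ are continuous and $\eta=0$ on $\partial\Omega$. The jump conditions imply $v\in\cX$.

Choose $r_0\in(0,1/2)$ so that $r$ is smooth on $\{|r|\le3r_0\}$ and this tube avoids $\partial\Omega$. Let $\vartheta=\vartheta(r)$ be smooth, odd and nondecreasing in $r$, equal to $r$ for $|r|\le r_0$, and constant for $r\ge2r_0$. Let $\xi=\kappa(r)n$, where $\kappa\ge0$ is smooth, even, nonincreasing in $|r|$, equal to $1-r^2$ for $|r|\le r_0$, and zero for $|r|\ge2r_0$. Then $1-|\xi|^2$ is comparable to $\vartheta^2$.

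\subsection{The main theoretical result}

We take the standard initial data
\begin{equation}\label{data}
u(\cdot,0)=v(\cdot,0),\qquad\phi(\cdot,0)=q\big(\vartheta(\cdot,0)/\ep\big).
\end{equation}
The error functions are
\[
w=u-v,\qquad f=\Psi-\bar\Psi,\qquad\text{where}\quad\Psi=\psi(\phi),\quad\bar\Psi=\frac\sigma2\sgn r .
\]
The relative energy and the relative dissipation are
\begin{equation}\label{rel}
\begin{gathered}
\cE=\frac12\|w\|^2+E+V,\qquad\cD=\nu\|\nabla w\|^2+m\|\nabla\mu\|^2,\\
E=\int(e_\ep-\xi\cdot\nabla\Psi),\qquad V=-\int f\vartheta=\int|f||\vartheta| .
\end{gathered}
\end{equation}
An \emph{observable} is a pair $(F,G)$, where $F$ is a piecewise smooth vector field, $G$ is a smooth function, and both vanish for $t$ near $T$. Its error is
\begin{equation}\label{obs}
\cO(F,G)=\int_0^T\!\!\int\Big(F\cdot(u-v)+\frac\sigma2G\,(\sgn\phi-\sgn r)\Big)\,dt .
\end{equation}
Time averages of the volume, the moments and the rise velocity of a drop are typical examples.

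\begin{thm}\label{thm}
There are positive constants $\ep_0,c,C$, depending only on $\Omega$, $W$, $\nu$ and the two-phase flow, such that the following holds. Let $0<\ep\le\ep_0$ and $m>0$, let $\delta$ be given by \eqref{delta}, and let $(u,\phi,\mu)$ be any weak solution with the initial data \eqref{data}.
\begin{enumerate}
\item[(a)] We have $\sup_{[0,T]}\cE+\int_0^T\cD\,dt\le C\delta$. In particular,
\[
\|u-v\|_{L^\infty(0,T;L^2)\cap L^2(0,T;H^1)}+\|\sgn\phi-\sgn r\|_{L^\infty(0,T;L^1)}\le C\sqrt\delta .
\]
\item[(b)] For every observable, $|\cO(F,G)|\le C_{F,G}\,\delta$, with $C_{F,G}$ independent of $\ep$, $m$ and the weak solution.
\item[(c)] Suppose that $|\Gamma_t|$ is not constant on $[0,T]$. Then $\int_0^T(\cE+\cD)\,dt\ge c\delta$. Moreover, there is an observable $(F_*,G_*)$, depending only on the two-phase flow, with $\cO(F_*,G_*)\ge c\delta$. In particular,
\[
\|u-v\|_{L^1(\Omega\times(0,T))}+\|\sgn\phi-\sgn r\|_{L^1(\Omega\times(0,T))}\ge c\delta .
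\]
\end{enumerate}
\end{thm}

Since $(\sqrt{\ep m})^{2/3}(\ep^3/m)^{1/3}=\ep^{4/3}$, we always have
\begin{equation}\label{43}
\delta\ge\ep^{4/3},
\end{equation}
and the theorem has the following immediate consequence.

\begin{cor}
Suppose that $|\Gamma_t|$ is not constant. For $m=m_0\ep^\alpha$, the exact order in $\ep$ of the worst observable is
\[
\alpha\quad(0\le\alpha\le1),\qquad\frac{1+\alpha}2\quad(1\le\alpha\le\tfrac53),\qquad3-\alpha\quad(\tfrac53\le\alpha\le3).
\]
No choice of $m=m(\ep)$ gives an order above $4/3$. This order is attained if and only if $m/\ep^{5/3}$ stays between two positive constants.
\end{cor}

\begin{rem}
Only the properties of $W$ listed at the start of this section are used. Thus the theorem also holds for the quartic double well. In the scaling of \cite{CJLWW}, it shows that the model is exactly first order accurate, and that the optimal order is reached by multiplying the diffusion term by $\ep^{2/3}$.
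\end{rem}

\section{Optimal rate convergence analysis}\label{sec:proof}

Constants in this section may depend on the test functions, but never on $\ep$, $m$ or the weak solution. We fix a smooth even cutoff $0\le\chi\le1$, with $\chi=1$ on $[-4/5,4/5]$ and support in $(-1,1)$. We also fix a smooth even cutoff $0\le\beta\le1$, equal to one near $[-a,a]$ and supported in $(-1,1)$. In the tube we use the coordinates $x=y+rn(y)$, $y\in\Gamma_t$, with $dx=J\,dr\,dy$.

\subsection{Preliminary estimates}

Put $R=\ep\nabla\phi-s(\phi)\xi$. Completing the square gives
\[
E=\frac1{2\ep}\int\big(|R|^2+2W(\phi)-s(\phi)^2|\xi|^2\big),
\]
and therefore
\begin{equation}\label{coer}
\|R\|^2+\int_{\{|\phi|\ge a\}}W(\phi)+\int\vartheta^2\big(W(\phi)+\ep^2|\nabla\phi|^2\big)\le C\ep E .
\end{equation}
For the data \eqref{data}, $R=q'(\vartheta/\ep)(\nabla\vartheta-\xi)$ and $|\nabla\vartheta-\xi|\le C\vartheta^2$. The exponential decay of $q'$ and the energy law now yield
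\begin{equation}\label{basic}
\cE(0)\le C\ep^2,\qquad\int\big(W(\phi)+\ep^2|\nabla\phi|^2\big)\le C\ep,\qquad\cE+\int_0^T\cD\,dt\le C .
\end{equation}
For $g\in H^1(\Omega)$ and $0<L\le1$ we have, as in \cite{FH},
\begin{equation}\label{slice}
\int|f||g|\le C\sqrt V\|g\|_{H^1},\qquad\|g\|_{L^2(\{|r|\le r_0L\})}\le C\sqrt L\|g\|_{H^1}.
\end{equation}
Indeed, the $L^2(\Gamma_t)$ norm of $\sup_{|r|\le r_0}|g|$ is at most $C\|g\|_{H^1}$. Since $f$ is bounded, $(\int|f|\,dr)^2\le C\int|f||r|\,dr$ on each normal segment, and $f^2\le C|f||\vartheta|$ outside the tube.

The next lemma uses the symmetry of the profile to remove errors of size $\ep$.

\begin{lm}\label{lm:odd}
Let $b$ be an odd Borel function.
\begin{enumerate}
\item[(i)] Suppose that $|b|\le C\sqrt W$ and $0<L\le1$. If $|\omega|\le C$, $|\nabla\omega|\le C/L$ and $|\operatorname{supp}\omega|\le CL$, then
\[
\Big|\int\omega\,b(\phi)\Big|\le C\sqrt{\ep LE}+C\ep^{3/2}L^{-1/2}.
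\]
\item[(ii)] If $|b|\le Cs^2$ and $\omega$ is Lipschitz, then $|\int\omega\,b(\phi)|\le C(\ep\sqrt E+\ep^2)$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $B(\phi)=\int_{-a}^\phi b/s$ on $[-a,a]$, and $B=0$ elsewhere. Since $b$ is odd, $B(a)=0$. Hence $B$ is Lipschitz and $|B|\le Cs$. The definition of $R$ gives
\[
b(\phi)=\ep\,\xi\cdot\nabla B(\phi)-B'(\phi)\,\xi\cdot R+(1-|\xi|^2)b(\phi)\qquad\text{on }\{|\phi|<a\}.
\]
By \eqref{coer}, it follows that $\|b(\phi)-\ep\,\xi\cdot\nabla B(\phi)\|\le C\sqrt{\ep E}$. Also,
\[
\ep\Big|\int B(\phi)\nabla\cdot(\omega\xi)\Big|\le C\ep L^{-1/2}\|s(\phi)\|\le C\ep^{3/2}L^{-1/2}.
\]
This proves (i). In case (ii) we have $|B'|\le Cs$ and $|B|\le Cs^2$. The three terms then contribute at most $C\ep^2$, $C\ep\sqrt E$ and $C\ep E$.
\end{proof}

Part (ii), with $b=\frac\sigma2\sgn-\psi$, shows that for smooth $G$
\begin{equation}\label{sign}
\Big|\int Gf-\frac\sigma2\int G(\sgn\phi-\sgn r)\Big|\le C(\ep\sqrt E+\ep^2).
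\end{equation}
In particular, $\int Gf=O(\ep^2)$ at $t=0$.

The following quantity measures the failure of equipartition. The Cauchy inequality bounds it only by $\sqrt E$. The sharper estimate below is proved in Appendix~\ref{app:A}.

\begin{prop}\label{prop:equi}
If $g$ is Lipschitz and $\ep\le\ep_0$, then for almost every $t$
\[
\Big|\frac1\ep\int g\,s(\phi)\,\xi\cdot R\Big|\le C\big(E+V+\ep^2+\ep^{3/2}\|\nabla\mu\|\big).
\]
\end{prop}

\subsection{Consistency analysis}

By \eqref{basic}, parts (a) and (b) of the theorem are trivial when $\delta=1$. In this subsection and the next two we assume $\delta<1$, and write
\[
N=\cE+\delta,\qquad\cR=N+\sqrt{N\cD}.
\]
We show that $(w,f)$ solves the linearization of \eqref{sharp}, up to a residual of size $\cR$. For $\eta\in\cX$ define
\begin{align*}
\cA\eta&=D_t\eta-(\nabla v)^T\eta+\nu\Delta\eta,\\
Y[\eta]&=(\xi\cdot\nabla)\eta+(I-\xi\otimes\xi)(\nabla\eta)^T\xi,\\
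\cL\eta&=\Delta_\Gamma(\eta\cdot n)-\mathbf k\cdot\eta\quad\text{on }\Gamma_t,\qquad\mathbf k=\operatorname{div}_\Gamma\nabla^2r .
\end{align*}
The field $Y[\eta]$ is Lipschitz, piecewise smooth and supported in $\{|r|\le2r_0\}$.

\begin{lm}\label{lm:geo}
Both traces of $\nabla\cdot Y[\eta]$ on $\Gamma_t$ equal $\cL\eta$. Moreover, $D_t(\nabla\cdot\xi)+\cL v=0$ on $\Gamma_t$.
\end{lm}

\begin{proof}
Let $P=I-n\otimes n$ and $A=\nabla^2r$. Then
\[
Y[\eta]=(\xi\cdot\nabla)\eta+\kappa\big(P\nabla(\eta\cdot n)-A\eta\big)+\kappa(1-\kappa^2)(n\cdot\partial_n\eta)\,n .
\]
The first term has divergence $\partial_j\xi_i\,\partial_i\eta_j$, which equals $A:\nabla\eta$ on $\Gamma_t$. The second term is tangent to the level sets of $r$. Its divergence on $\Gamma_t$ is therefore the surface divergence $\Delta_\Gamma(\eta\cdot n)-A:\nabla\eta-\mathbf k\cdot\eta$. The third term is $O(r^2)$. This proves the first claim.

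Next, $D_tn=P\nabla(D_tr)-P(\nabla v)^Tn$ and $D_t(\nabla\cdot\xi)=\nabla\cdot D_t\xi-\partial_j\xi_i\,\partial_iv_j$. Hence
\[
D_t(\nabla\cdot\xi)+\nabla\cdot Y[v]=\nabla\cdot\Big(\kappa P\nabla(D_tr)+\big(\kappa'D_tr+\kappa(1-\kappa^2)\,n\cdot\partial_nv\big)n\Big).
\]
The tangential part of this field vanishes on $\Gamma_t$, and its normal part is $O(r^2)$.
\end{proof}

\begin{prop}\label{prop:cons}
Let $\eta\in\cX$, and let $\zeta$ and $G$ be smooth functions with $D_t\zeta-\cL\eta=G$ on $\Gamma_t$. Then for every $t\in[0,T]$
\begin{equation}\label{cons}
\Big[\int(w\cdot\eta+f\zeta)\Big]_0^t=\int_0^t\!\!\int\Big(w\cdot(\cA\eta+\bar\Psi\nabla\zeta)+fG\Big)dt'
+O\Big(\sqrt{\delta N(t)}+\int_0^t\cR\,dt'\Big).
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: the momentum equation.} Test both momentum equations with $\eta$ and subtract. We use \eqref{stress} and the identity $\int_{\Gamma_t}H\eta\cdot n=\int_{\Gamma_t}n\cdot\partial_n\eta$. The result is
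\[
\frac d{dt}\int w\cdot\eta=\int w\cdot\cA\eta+\int w\otimes w:\nabla\eta+\int\ep\nabla\phi\otimes\nabla\phi:\nabla\eta-\sigma\int_{\Gamma_t}n\cdot\partial_n\eta .
\]
Put $g=\xi\cdot(\nabla\eta)\xi$, which is Lipschitz. Substituting $\ep\nabla\phi=s\xi+R$ gives the pointwise identity
\[
\ep\nabla\phi\otimes\nabla\phi:\nabla\eta=\nabla\Psi\cdot Y[\eta]+\frac1\ep\Big(g\,s\,\xi\cdot R+R\otimes R:\nabla\eta-g\,s^2(1-|\xi|^2)\Big).
\]
By Proposition~\ref{prop:equi}, \eqref{coer} and $\ep^{3/2}\|\nabla\mu\|\le\sqrt{\delta\cD}$, the last group of terms has integral $O(\cR)$. Moreover, $\sigma\int_{\Gamma_t}n\cdot\partial_n\eta=-\int\bar\Psi\,\nabla\cdot Y[\eta]$. We arrive at
\begin{equation}\label{mom}
\frac d{dt}\int w\cdot\eta=\int w\cdot\cA\eta-\int f\,\nabla\cdot Y[\eta]+O(\cR).
\end{equation}

\emph{Step 2: the phase equation.} Let $L=\min\{1,\delta/\ep\}$. Put $\chi_L=\chi(r/(r_0L))$ if $L<1$, and $\chi_L\equiv1$ if $L=1$. From \eqref{delta} and \eqref{43},
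\begin{equation}\label{L}
\ep L\le\delta,\qquad\frac mL\le\delta,\qquad L^3\ge\ep,\qquad\text{and}\quad\frac m{\ep L^2}\le1\ \text{ if }L<1 .
\end{equation}
Let $c_0=\sigma/(2a)$ and $b(\phi)=c_0\phi-\psi(\phi)$. This function is odd and vanishes at $\pm a$, so that $|b|\le C\sqrt W$. We follow the evolution of
\[
\Psi+\chi_Lb(\phi)=c_0\chi_L\phi+(1-\chi_L)\psi(\phi).
\]
By \eqref{chain} and $\frac d{dt}\int\bar\Psi\zeta=\int\bar\Psi D_t\zeta$,
\[
\frac d{dt}\int\big(f+\chi_Lb(\phi)\big)\zeta=\int fD_t\zeta+\int\bar\Psi\,w\cdot\nabla\zeta+I_1+I_2+I_3+I_4,
\]
where
\begin{gather*}
I_1=\int f\,w\cdot\nabla\zeta,\qquad I_2=\int b(\phi)D_t(\chi_L\zeta),\qquad I_3=\int b(\phi)\,w\cdot\nabla(\chi_L\zeta),\\
I_4=-m\int\nabla\mu\cdot\nabla\Big(\zeta\big(c_0\chi_L+(1-\chi_L)s(\phi)\big)\Big).
\end{gather*}
Note that $\|w\|_{H^1}\le C(\sqrt N+\sqrt\cD)$. Thus \eqref{slice} gives $|I_1|\le C\cR$.

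The function $D_tr$ is Lipschitz in the tube and vanishes on $\Gamma_t$. Hence both $D_t(\chi_L\zeta)$ and $\chi_L\zeta$ are admissible weights in Lemma~\ref{lm:odd}(i). By \eqref{L} and \eqref{43}, $\ep^{3/2}L^{-1/2}\le\ep^{4/3}\le\delta$, and so
\begin{equation}\label{I2}
|I_2|+\Big|\int\chi_Lb(\phi)\zeta\Big|\le C\sqrt{\delta N}.
\end{equation}

On the supports of $\nabla\chi_L$ and $1-\chi_L$ we have $|\vartheta|\ge cL$. Therefore \eqref{coer}--\eqref{slice} and \eqref{L} give
\[
|I_3|\le C\Big(\sqrt\ep+\frac1L\cdot\frac{\sqrt{\ep E}}L\Big)\sqrt L\,\|w\|_{H^1}\le C(\sqrt\delta+\sqrt E)\|w\|_{H^1}\le C\cR,
\]
and
\[
|I_4|\le C\sqrt\cD\,\Big(\frac mL+m\|(1-\chi_L)\nabla\phi\|^2\Big)^{1/2}\le C\sqrt{\cD(\delta+E)} .
\]
In the last step, the gradient term is zero if $L=1$, and is at most $CmE/(\ep L^2)$ otherwise.

\emph{Step 3.} We add the results of the two steps and integrate in time. The terms $\int\chi_Lb(\phi)\zeta$ at the endpoints are bounded by \eqref{I2}. Finally, Lemma~\ref{lm:geo} shows that $|D_t\zeta-\nabla\cdot Y[\eta]-G|\le C|\vartheta|$. The integral of this function against $f$ is thus $O(V)$, and \eqref{cons} follows.
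\end{proof}

\subsection{A rough error estimate}

Let $\zeta_*=\nabla\cdot\xi-\vartheta$. An integration by parts gives $E_\ep(\phi)-\sigma|\Gamma_t|=E+V-\int f\zeta_*$. Subtracting \eqref{law0} from \eqref{law}, we obtain
\begin{equation}\label{compare}
\cE(t)+\int_0^t\cD\,dt'\le\cE(0)+\Big[\int(f\zeta_*-v\cdot w)\Big]_0^t+2\nu\int_0^t\!\!\int w\cdot\Delta v\,dt' .
\end{equation}
This inequality is valid for every $m>0$.

We apply Proposition~\ref{prop:cons} with $\eta=-v$, $\zeta=\zeta_*$ and $G=0$, as Lemma~\ref{lm:geo} permits. Up to a gradient, \eqref{sharp} states that $D_tv-\nu\Delta v=\bar\Psi\nabla(\nabla\cdot\xi)$. The fields $(\nabla v)^Tv$ and $\bar\Psi\nabla\vartheta$ are also gradients. Hence
\[
\int w\cdot\big(\cA(-v)+\bar\Psi\nabla\zeta_*\big)=-2\nu\int w\cdot\Delta v ,
\]
and the linear terms in \eqref{compare} cancel. What remains is
\[
N(t)+\int_0^t\cD\,dt'\le C\delta+C\sqrt{\delta N(t)}+C\int_0^t\big(N+\sqrt{N\cD}\big)\,dt' .
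\]
The Young and Gronwall inequalities lead to
\begin{equation}\label{rough}
\sup_{[0,T]}N+\int_0^T(\cD+\cR)\,dt\le C\delta .
\end{equation}
Since $|\sgn\phi-\sgn r|\le C|f|$, part (a) follows from \eqref{rough} and \eqref{slice}.

\subsection{The refined error estimate}

By \eqref{rough}, the residual in \eqref{cons} is $O(\delta)$, although the error itself is so far only known to be $O(\sqrt\delta)$. We exploit this through the adjoint problem, which involves neither $\ep$ nor $m$. Its solvability is proved in Appendix~\ref{app:B}.

\begin{prop}\label{prop:dual}
For every observable $(F,G)$ there are $\eta\in\cX$ and a smooth function $\zeta$, both vanishing for $t$ near $T$, such that for some $\pi$
\begin{equation}\label{dual}
\cA\eta+\bar\Psi\nabla\zeta+\nabla\pi=F\quad\text{in }\Omega,\qquad D_t\zeta-\cL\eta=G\quad\text{on }\Gamma_t .
\end{equation}
\end{prop}

We use this pair in \eqref{cons} with $t=T$. The left side is $O(\ep^2)$, because $w(0)=0$ and $\int f\zeta=O(\ep^2)$ at $t=0$. Therefore
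\[
\Big|\int_0^T\!\!\int(F\cdot w+Gf)\,dt\Big|\le C\delta .
\]
By \eqref{sign}, this integral differs from $\cO(F,G)$ by at most $C(\ep\sqrt\delta+\ep^2)\le C\delta$. Part (b) is proved.

\subsection{The lower bound}

Now $m>0$ is arbitrary. Fix $T_1<T$ such that $|\Gamma_t|$ is not constant on $[0,T_1]$, and put $K=\int_0^{T_1}(\cE+\cD)\,dt$.

\begin{lm}\label{lm:low}
If $\ep\le\ep_0$, then $K\ge c\delta$.
\end{lm}

\begin{proof}
By \eqref{coer} and \eqref{basic}, the functions $e_\ep$ and $s^2/\ep$ differ from $\xi\cdot\nabla\Psi$ by $O(\sqrt E)$ in $L^1$. So does $\ep\nabla\phi\otimes\nabla\phi$ from $(\xi\cdot\nabla\Psi)\,\xi\otimes\xi$. For Lipschitz $g$, \eqref{slice} gives $\int g\,\xi\cdot\nabla\Psi=\sigma\int_{\Gamma_t}g+O(\sqrt V)$. Together with \eqref{stress}, these facts imply
\begin{equation}\label{GT}
\frac1\ep\int s(\phi)^2=\sigma|\Gamma_t|+O(\sqrt\cE),\qquad
\int\mu\,Y\cdot\nabla\phi=\sigma\int_{\Gamma_t}H\,Y\cdot n+O(\sqrt\cE),
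\end{equation}
for every $Y\in W^{2,\infty}$ that vanishes on $\partial\Omega$.

\emph{Step 1: stretching.} We use \eqref{chain} with $b=s^2$ and $\zeta=1$. Since $\|\nabla\phi\|\le C\ep^{-1/2}$,
\[
\Big|\frac d{dt}\frac1\ep\int s(\phi)^2\Big|\le C\frac m{\ep^{3/2}}\|\nabla\mu\|\le C\sqrt{\frac m{\ep^3}}\sqrt\cD .
\]
With \eqref{GT} this gives
\[
0<\int_0^{T_1}\big||\Gamma_t|-|\Gamma_0|\big|\,dt\le C\Big(\ep+\sqrt K+\sqrt{mK/\ep^3}\Big).
\]
Hence $K\ge c\min\{1,\ep^3/m\}$.

\emph{Step 2: bulk diffusion.} Take $Y=v$ in \eqref{GT}. The left side equals $-\int\phi\,v\cdot\nabla\mu$. By \eqref{law0},
\[
0<\int_0^{T_1}\Big|\frac d{dt}|\Gamma_t|\Big|\,dt\le C\big(\sqrt{K/m}+\sqrt K\big).
\]
Hence $K\ge c\min\{1,m\}$.

\emph{Step 3: the diffusive layer.} Let $M$ be a large constant. If $m\ge\ep$ or $m\le M\ep^{5/3}$, then $\sqrt{\ep m}\le m+M^{3/2}\ep^3/m$, and the first two steps suffice. Otherwise put $\ell=\sqrt{m/\ep}\le1$, so that $\ep/\ell^3\le M^{-3/2}$. We must show that $K\ge c\,\ep\ell$.

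Suppose that $K\le\gamma\ep\ell$ with $\gamma\le1$. By \eqref{law0}, $\int_{\Gamma_t}H^2\ge c$ on some subinterval of $[0,T_1]$. Choose a time in this subinterval at which \eqref{mu} holds and
\[
\cE\le C\gamma\ep\ell,\qquad\|\nabla\mu\|^2\le C\gamma/\ell .
\]
Below, $o(1)$ refers to $\ep\to0$, uniformly in $m$. Let $\bar\phi=a\sgn r$. Since $|\phi-\bar\phi|^2\le C(|f|+W(\phi))$, we have $\|\phi-\bar\phi\|\le C(\ep\ell)^{1/4}$.

We first bound the mean value $\langle\mu\rangle$, as in \cite{Chen}. Taking $Y=\xi$ in \eqref{GT} gives
\[
\langle\mu\rangle\int\xi\cdot\nabla\phi=\int\phi\,\nabla\cdot\big((\mu-\langle\mu\rangle)\xi\big)+O(1).
\]
Since $\int\xi\cdot\nabla\phi=2a|\Gamma_t|+o(1)$, it follows that $\|\mu\|_{H^1}\le C\ell^{-1/2}$.

Next take $Y=-(\nabla\cdot\xi)\xi$ in \eqref{GT}. Integrate by parts and replace $\phi$ by $\bar\phi$. This costs at most $C\|\phi-\bar\phi\|\,\|\mu\|_{H^1}\le C(\ep/\ell)^{1/4}=o(1)$, and yields
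\begin{equation}\label{trace}
2a\int_{\Gamma_t}\mu H=\sigma\int_{\Gamma_t}H^2+o(1).
\end{equation}

We now show that the left side of \eqref{trace} is small. Put
\[
\omega=\frac{H(y)\,\chi(r/(r_0\ell))}{J\,r_0\int_{\mathbb R}\chi}.
\]
Then $\ell^{-1}\int\mu\omega$ is the integral over $\Gamma_t$ of $H$ times a normal average of $\mu$. Hence
\[
\Big|\int_{\Gamma_t}\mu H-\frac1\ell\int\mu\omega\Big|\le C\sqrt\ell\,\|\nabla\mu\|\le C\sqrt\gamma .
\]
By \eqref{coer}, the set $\{\beta(\phi)\ne1\}$ has measure at most $C\ep E$. Thus
\[
\frac1\ell\Big|\int\mu\,(1-\beta(\phi))\,\omega\Big|\le C\ell^{-3/2}\sqrt{\ep E}=o(1).
\]
Finally we test \eqref{mu} with $\beta(\phi)\omega$. Lemma~\ref{lm:odd}(i) applies to the odd function $W'\beta$. The gradient terms are at most $CE+C\sqrt{\ep/\ell}$, since $\ep\nabla\phi=R$ where $\beta'(\phi)\neq0$. Therefore
\[
\frac1\ell\Big|\int\mu\,\beta(\phi)\,\omega\Big|\le C\Big(\sqrt{\frac E{\ep\ell}}+\sqrt{\frac\ep{\ell^3}}+\frac E\ell\Big)\le C\big(\sqrt\gamma+M^{-3/4}\big)+o(1).
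\]
Combined with \eqref{trace}, these bounds give $\int_{\Gamma_t}H^2\le C(\sqrt\gamma+M^{-3/4})+o(1)$. This is impossible when $\gamma$, $1/M$ and $\ep$ are small.
\end{proof}

It remains to construct the observable. Let $\varpi(t)\ge0$ be smooth, equal to one on $[0,T_1]$ and zero near $T$. Put $\hat\varpi(t)=\int_t^T\varpi$, and define
\[
F_*=2\nu\hat\varpi\,\Delta v-\varpi v,\qquad G_*=\varpi\,\zeta_* .
\]
We multiply \eqref{compare} by $\varpi$, integrate in time, and use \eqref{basic} and \eqref{sign}:
\[
\int_0^T(\varpi\cE+\hat\varpi\cD)\,dt\le\cO(F_*,G_*)+C\ep\int_0^T\varpi\sqrt E\,dt+C\ep^2 .
\]
The middle term on the right is absorbed by the Young inequality. Since $\hat\varpi\ge c$ on $[0,T_1]$, we get $\cO(F_*,G_*)\ge cK-C\ep^2$. Lemma~\ref{lm:low} and \eqref{43} now give part (c), and the proof of Theorem~\ref{thm} is complete.

\begin{rem}
The law \eqref{delta} is two-sided for observables and for $\int_0^T(\cE+\cD)\,dt$. For the $L^2$ norm of the velocity error alone, the upper bound proved here is $C\sqrt\delta$. We do not claim that this is sharp, since $\cE$ and $\cD$ also contain the energy of the layers. The obstruction at order $4/3$ holds for the combined velocity and interface error in every norm at least as strong as $L^1$.
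\end{rem}

\section{Concluding remarks}\label{sec:end}

We have identified the exact order $m+\sqrt{\ep m}+\ep^3/m$ of the modeling error of the Flory-Huggins CHNS system, for all weak solutions in two and three dimensions. The optimal mobility is $\ep^{5/3}$, and the accuracy is then $\ep^{4/3}$. The exponent $5/3$ lies in the range proposed in \cite{Jacqmin} and is close to the value observed in \cite{DSB}. The present theorem assumes equal densities and viscosities, so it does not literally cover those computations. Unequal material parameters, contact lines, and the sharp rate in strong norms are not treated here.

\appendix

\section{Proof of Proposition~\ref{prop:equi}}\label{app:A}

We fix the time and write $x=y+\ep z\,n(y)$, with $z\in I=(-Z,Z)$ and $Z=r_0/\ep$. Let $\varphi(y,z)=\phi(x)$. A prime on a function of $z$ denotes $\partial_z$, and $\|\cdot\|_I$ is the $L^2(I)$ norm. Let $\tilde s=s$ on $[-a,a]$ and $\tilde s=-\sqrt{2W}$ elsewhere. This function is smooth, and $\pm\tilde s'(\pm a)<0$. Put $\rho=\varphi'-\tilde s(\varphi)$, and define the excess of a normal line by
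\[
e(y)=\|\rho\|_I^2+\|\ep\nabla_y\varphi\|_I^2+\int_IW(\varphi)\mathbf 1_{\{|\varphi|>a\}}\,dz+\int_{-r_0}^{r_0}|f||r|\,dr .
\]
By \eqref{coer} and $|\int_Is(\varphi)\varphi'\,dz|\le\sigma$,
\begin{equation}\label{A1}
\int_\Gamma e\le C(E+V),\qquad\|\varphi'\|_I^2+\|s(\varphi)\|_I^2\le C(1+e).
\end{equation}
Also by \eqref{coer}, $\ep^{-1}\int(|\vartheta|\,s\,|R|+\vartheta^2s^2)\le CE$. We may therefore replace $g$, $J$ and $\kappa$ by their values on $\Gamma$:
\begin{equation}\label{A2}
\frac1\ep\int g\,s(\phi)\,\xi\cdot R=\int_\Gamma g(y)\int_Is(\varphi)\rho\,dz\,dy+O(E).
\end{equation}
A line is called \emph{good} if $e(y)\le e_0$, where $e_0$ is a small constant fixed below. On the other lines, $1+e\le Ce$. We write $q_h=q(\cdot-h)$.

\medskip\noindent\emph{Step 1: good lines are close to a profile.} On a good line, the last term in $e$ forces $\varphi$ to change sign in $(-Z/4,Z/4)$. Let $h_0$ be a zero of $\varphi$ in this interval, and let $\varphi_0=\varphi-q_{h_0}$. Then
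\[
\varphi_0'=k\varphi_0+\rho,\qquad\varphi_0(h_0)=0,
\]
where $k$ is a difference quotient of $\tilde s$. As long as $|\varphi_0|$ is small, $k$ is bounded, and $k\sgn(z-h_0)\le-c$ for $|z-h_0|\ge C$. Integration away from $h_0$ then gives $|\varphi_0(z)|\le C\int_I\exp(-c|z-z'|)\,|\rho(z')|\,dz'$. For small $e_0$, a continuity argument shows that $|\varphi_0|$ stays small on all of $I$, and that $\|\varphi_0\|_{H^1(I)}\le C\sqrt e$.

Let $S$ be a smooth odd function with $S=1$ on $[a/2,\infty)$. On every line, define
\[
h(y)=-\frac12\int_IS(\varphi)\,dz .
\]
For $\varphi=q_{h_0}$ this formula returns $h_0$. On a good line, $S(\varphi)$ and $S(q_{h_0})$ differ only where $|z-h_0|\le C$. Hence $|h-h_0|\le C\sqrt e$, and
\begin{equation}\label{A3}
\|\tilde\varphi\|_{H^1(I)}\le C\sqrt e\quad\text{on good lines},\qquad\text{where }\tilde\varphi=\varphi-q_h .
\end{equation}

\medskip\noindent\emph{Step 2: the test function.} Let $Q(z)=zq'(z)\chi(2z/Z)$, which is odd. For a small constant $\gamma$, put
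\[
\omega(y,z)=\chi\big(\|\tilde\varphi\|_I^2/\gamma\big)\,\chi(3h/Z)\,\beta(\varphi)\,\big(Q(z-h)-\lambda(y)\chi(z-h)\big),
\]
where $\lambda(y)$ is chosen so that $\int_I\omega\,dz=0$. Consider a line with $\|\tilde\varphi\|_I^2\le\gamma$ and $|h|\le Z/3$; on all other lines $\omega=0$. Since $1-\beta(\varphi)\le C\tilde\varphi^2$, we have $\int_I\beta(\varphi)\chi(z-h)\,dz\ge1$ for small $\gamma$. Thus $\lambda$ is well defined and bounded.

On such a line the set $\{S'(\varphi)\ne0\}$ has bounded measure, by the Chebyshev inequality. Hence $|\nabla_yh|\le C\|\nabla_y\varphi\|_I$. The same bound follows for the gradients of $\|\tilde\varphi\|_I^2$ and $\lambda$. Consequently $\omega$ is an $H^1$ function with compact support in the tube, and
\begin{equation}\label{A4}
|\omega|\le C\exp(-c|z-h|),\qquad\|\omega'\|_I\le C\sqrt{1+e},\qquad\|\nabla_y\omega\|_I\le C\|\nabla_y\varphi\|_I .
\end{equation}
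Because $\omega$ has zero mean, it has a primitive $\hat\omega$ with compact support in $I$ and $\|\hat\omega\|_I\le C$. Finally we choose $e_0$ so small that, on good lines, the first three factors in $\omega$ equal one. On those lines $\lambda=0$ and $\omega=Q(z-h)$.

\medskip\noindent\emph{Step 3: testing the equation.} We test \eqref{mu} with $g(y)\omega/J$. The left side is
\[
\ep\int_\Gamma g\int_I\mu\,\omega\,dz\,dy=-\ep\int_\Gamma g\int_I\mu'\,\hat\omega\,dz\,dy=O\big(\ep^{3/2}\|\nabla\mu\|\big).
\]
By \eqref{A4}, the tangential derivatives on the right side contribute $O(\int_\Gamma(e+\ep^2))$. The remaining terms are
\[
\int_\Gamma g\,\Lambda\,dy-\ep\int_\Gamma g\int_I\frac{\partial_rJ}J\,\varphi'\omega\,dz\,dy,\qquad
\Lambda(y)=\int_I\big(\varphi'\omega'+W'(\varphi)\omega\big)\,dz .
\]
Consider the inner integral that contains $J$. On a line that is not good, it is at most $C\sqrt{1+e}\le Ce$. On a good line, we freeze $\partial_rJ/J$ at $z=h$ and use \eqref{A3} and $\int q'Q\,dz=0$. The integral is then $O(\ep+\sqrt e)$. Altogether,
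\begin{equation}\label{A5}
\Big|\int_\Gamma g\,\Lambda\,dy\Big|\le C\big(E+V+\ep^2+\ep^{3/2}\|\nabla\mu\|\big).
\end{equation}

\medskip\noindent\emph{Step 4: comparison.} We claim that on almost every line
\begin{equation}\label{A6}
\Big|\Lambda-\int_Is(\varphi)\rho\,dz\Big|\le C(e+\ep^2).
\end{equation}
If the line is not good, both terms are at most $C(1+e)\le Ce$. This follows from \eqref{A1} and \eqref{A4}, since $W'$ is bounded on the support of $\beta$.

On a good line we expand in $\tilde\varphi$. The profile satisfies $q''=W'(q)$ and
\[
-(zq')''+W''(q)\,zq'=-2q'' .
\]
The cutoff in $Q$ causes only exponentially small errors. Hence, by \eqref{A3},
\[
\Lambda=-2\int_Iq_h''\,\tilde\varphi\,dz+O(e+\ep^2).
\]
On the other hand, $s(\varphi)=q_h'+O(|\tilde\varphi|)$ and $\rho=\tilde\varphi'-s'(q_h)\tilde\varphi+O(\tilde\varphi^2)$. Since $s'(q)q'=q''$, an integration by parts gives
\[
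\int_Is(\varphi)\rho\,dz=-2\int_Iq_h''\,\tilde\varphi\,dz+O(e+\ep^2).
\]
This proves \eqref{A6}. The proposition follows from \eqref{A1}, \eqref{A2}, \eqref{A5} and \eqref{A6}.

\section{Proof of Proposition~\ref{prop:dual}}\label{app:B}

For a divergence-free test field $\eta'$, we have $\int\bar\Psi\nabla\zeta\cdot\eta'=-\sigma\int_{\Gamma_t}\zeta\,\eta'\cdot n$. Thus only the restriction of $\zeta$ to the interface enters \eqref{dual}. It suffices to construct this restriction and to extend it smoothly.

\medskip\noindent\emph{Step 1: a fixed interface.} Choose a smooth vector field that equals $v$ on the interface and vanishes near $\partial\Omega$, and let $X_t$ be its flow. We pull back by
\[
\hat\zeta=\zeta\circ X_t,\qquad\hat\eta=\det(\nabla X_t)\,(\nabla X_t)^{-1}\,\eta\circ X_t .
\]
Then $\hat\eta$ is divergence-free, and $D_t\zeta$ becomes $\partial_t\hat\zeta$. Moreover, $\hat\eta\cdot n_0=j\,(\eta\cdot n)\circ X_t$ on $\Gamma_0$, where $n_0$ is the normal of $\Gamma_0$ and $j$ is the surface Jacobian. Let $\Sigma_t$ be the pullback of $(1-\Delta_{\Gamma_t})^{-1}$, multiplied by $j$. It defines an equivalent inner product on $H^{-1}(\Gamma_0)$. Applying $\Sigma_t$ to the second equation of \eqref{dual} gives
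\begin{equation}\label{B1}
\Sigma_t\,\partial_t\hat\zeta+\hat\eta\cdot n_0=\Sigma_t\big((\eta\cdot n-\mathbf k\cdot\eta+G)\circ X_t\big).
\end{equation}
Let $\mathbb H=L^2_{\rm div}\times H^{-1}(\Gamma_0)$ and $\mathbb V=H^1_{0,\rm div}\times H^{-1}(\Gamma_0)$, where the subscript indicates solenoidal fields. With $\tau=T-t$ and $U=(\hat\eta,\hat\zeta)$, the weak form of \eqref{dual} is
\begin{equation}\label{B2}
\begin{gathered}
\mathsf M_\tau(\partial_\tau U,U')+\mathsf a_\tau(U,U')+\mathsf J(U,U')=\langle\mathsf F_\tau,U'\rangle\quad\text{for all smooth }U'\in\mathbb V,\\
\mathsf J(U,U')=\sigma\int_{\Gamma_0}\big(\hat\zeta\,\hat\eta'\cdot n_0-\hat\zeta'\,\hat\eta\cdot n_0\big).
\end{gathered}
\end{equation}
Here $\mathsf M_\tau$ is an equivalent inner product on $\mathbb H$. The form $\mathsf a_\tau$ contains the viscous and lower order terms. It is bounded on $\mathbb V$, and $\mathsf a_\tau(U,U)\ge c\|U\|_{\mathbb V}^2-C\|U\|_{\mathbb H}^2$. The datum $\mathsf F_\tau\in\mathbb H'$ vanishes near $\tau=0$. The coupling $\mathsf J$ is skew and does not depend on $X_t$.

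To obtain tangential regularity, we add parameters. Let $\Theta_\lambda$, $\lambda\in[-1,1]^k$, be a composition of the flows of $k$ smooth vector fields that are tangent to $\Gamma_0$ and vanish near $\partial\Omega$. Replacing $X_t$ by $X_t\circ\Theta_\lambda$ leads to a system of the form \eqref{B2} with the same $\mathsf J$. The two phases are now fixed, so $\mathsf M$, $\mathsf a$ and $\mathsf F$ are smooth in $(\tau,\lambda)$.

\medskip\noindent\emph{Step 2: existence and uniqueness.} We use a Galerkin approximation with zero initial data. The basis consists of smooth pairs whose span is dense, in the $C^1$ norm, among the test functions. Apply a derivative $\partial^\iota$ in $(\tau,\lambda)$, test with $\partial^\iota U$, and sum over all $\iota$ of the same order. The form $\mathsf J$ drops out, because it is skew and constant. All derivatives of $U$ vanish at $\tau=0$. Induction on the order and the Gronwall inequality therefore bound every $\partial^\iota U$ in $L^\infty_\tau\mathbb H\cap L^2_\tau\mathbb V$. In the limit we get a solution $U_\lambda$ that is smooth in $(\tau,\lambda)$ with values in $\mathbb V$ and vanishes near $\tau=0$.

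For fixed $\lambda$, such a solution is unique. Indeed, \eqref{B1} gives $\hat\eta\cdot n_0\in H^1(\Gamma_0)$. Every function in $H^{1/2}(\Gamma_0)$ with zero mean on each component is the normal trace of a field in $H^1_{0,\rm div}$, through a bounded extension that preserves smoothness. Hence the first component of \eqref{B2} gives $\hat\zeta\in H^{-1/2}(\Gamma_0)$. It follows that \eqref{B2} extends to all $U'\in\mathbb V$ and that $\mathsf J(U,U)=0$. The energy estimate then gives uniqueness.

\medskip\noindent\emph{Step 3: regularity.} By uniqueness, $U_\lambda$ is the pullback of $U_0$ by $\Theta_\lambda$. Differentiation at $\lambda=0$ shows that all iterated tangential derivatives of $U_0$ are smooth in time, with values in $H^1\times H^{-1}(\Gamma_0)$. Hence $\hat\zeta$ and the trace of $\hat\eta$ are smooth on $\Gamma_0\times[0,T]$.

In each phase, $\eta$ now solves a stationary Stokes system with smooth Dirichlet data. If $\hat\eta\in C^\infty([0,T];H^i(\Omega_0^\pm))$ for some $i\ge1$, the pulled-back right side lies in $C^\infty([0,T];H^{i-1}(\Omega_0^\pm))$. By the regularity theory for the Stokes system \cite[Theorem IV.6.1]{Galdi}, the pulled-back Dirichlet problem is a smooth family of isomorphisms between the corresponding Sobolev spaces. Thus $\hat\eta\in C^\infty([0,T];H^{i+1}(\Omega_0^\pm))$, and by induction $\eta$ is piecewise smooth.

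Finally, the surface force in the weak formulation is normal to $\Gamma_t$, so the tangential part of $[\partial_n\eta]$ vanishes. Its normal part vanishes because $\eta$ is continuous and divergence-free. Therefore $\eta\in\cX$, and the proof is complete.

\end{document}
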